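# A Sharp Transition from Random Matrix to Poisson Statistics for Fully Connected Quantum Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the fully connected quantum graph with $V$ vertices, rationally independent bond lengths, and a vertex scattering potential of dimensionless strength $\Lambda$. Kottos and Smilansky found numerically that its spectrum has random matrix statistics, which give way to Poisson statistics as $\Lambda$ grows. We prove that for large graphs this change is a sharp transition at $\Lambda_c=(3\sqrt3/\pi^2)\log V$. If $\Lambda/\Lambda_c$ tends to a positive limit below one, the local level process converges to that of the Gaussian orthogonal ensemble. If the limit exceeds one, the process converges to the Poisson process and the wave functions concentrate on single bonds.

## I. INTRODUCTION

Wave equations on networks originated in models of organic molecules [1], and their exact trace formula goes back to Roth [2]. Kottos and Smilansky [3] made them a testing ground for the Bohigas–Giannoni–Schmit conjecture [4]. Their computations on small fully connected graphs agreed with the Gaussian orthogonal ensemble (GOE), and showed a crossover to Poisson statistics when the vertex potential was increased.

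The random matrix behavior has since been supported by periodic orbit expansions [5], by a criterion based on the classical spectral gap [6], and by supersymmetry [7]. The recent review [8] notes that this understanding falls short of mathematical proof. The closest rigorous work is that of Maltsev and Osman [9]. They obtain the random matrix variance of mesoscopic linear statistics when the graph or its vertex matrices are random, and record the conjecture for deterministic quantum graphs as open. The recent universality theorems for random regular graphs [10] concern discrete operators. We know of no earlier determination of the position of the crossover in large graphs.

Here we treat individual graphs, on the scale of the mean spacing. We prove both GOE and Poisson statistics, and locate the point at which one replaces the other.

The secular matrix of the graph has entries with Cauchy tails, so the problem is related to Lévy matrices [11]. For these, Aggarwal, Lopatto and Yau [12] proved GOE statistics in part of the delocalized phase. Aggarwal, Bordenave and Lopatto [13] established a mobility edge for certain tail indices below one. Our matrix has the marginal index one, its diagonal depends on its other entries, and it must be studied at a diverging energy.

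Several ideas are borrowed:

- the recursion for the self-energy [14] and delocalization through rare resonances [15], from the Anderson model on trees;
- a decoupling step in the spirit of [16], and Lloyd's averaging rule [17];
- the flow on the torus of phases [18];
- the replacement of small entries by a Gaussian matrix [12], followed by the theorem of Landon, Sosoe and Yau [19].

Section II states the result. Section III develops the tools and computes the critical constant. Section IV treats the Poisson side. Sections V and VI prove delocalization and GOE statistics on the other side, and Section VII concludes.

## II. FULLY CONNECTED GRAPHS: DEFINITIONS AND MAIN RESULT

The graph $K_V$ has valency $v=V-1$ and $B=Vv/2$ bonds. The lengths $L_b$ are rationally independent, have mean $\langle L\rangle$, and lie in a fixed compact subinterval of $(0,\infty)$. Wave functions solve $-\Psi''=k^2\Psi$ on the bonds and are continuous. At each vertex $i$ the outgoing derivatives add up to $\lambda\varphi_i$, where $\varphi_i$ is the value at $i$. As in [3] we put $\Lambda=\lambda/(vk)$, and we write $\mu=v\Lambda$.

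For $b=(i,j)$ let $w_\pm=e_i\pm e_j$, and let $\Pi_b$ project on the coordinates $i,j$. With $\theta_b=kL_b$, the vertex conditions read $h\varphi=0$, where

$$h=\sum_b h_b(\theta_b)-\mu I,\qquad h_b(\theta)=\tfrac12\tan\tfrac\theta2\,w_+w_+^T-\tfrac12\cot\tfrac\theta2\,w_-w_-^T. \tag{1}$$

Thus $h_b$ has diagonal entries $c_b=-\cot\theta_b$ and off-diagonal entries $y_b=1/\sin\theta_b$. The levels are the zeros of the trigonometric polynomial $Z(\theta)=\det h\prod_b\sin\theta_b$. Their mean density is $\bar d=B\langle L\rangle/\pi$.

We use the spectral average of [3]. Draw $k$ uniformly from a window of width $\Delta_k$ about $k_0$ and record the points $\bar d(k_n-k)$. Let $\Delta_k\to\infty$ and $\Delta_k/k_0\to0$, with $\lambda=\mu k_0$. By the Kronecker–Weyl theorem and the continuity of zeros, the limit is the stationary point process

$$\mathcal X_V=\{\bar d\kappa:\ Z(\theta+\kappa L)=0\},$$

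where the $\theta_b$ are independent and uniform [18]. A *typical level* is one drawn from the Palm distribution of this process. If $\varphi$ is its unit null vector and $a_b=\varphi^Th_b'(\theta_b)\varphi\ge0$, the share of $\int|\Psi|^2$ carried by the bond $b$ is proportional to $L_ba_b$.

**Theorem.** *Let $V\to\infty$ with $\Lambda/\log V\to\gamma\in(0,\infty)$, and put*

$$\gamma_c=\frac{3\sqrt3}{\pi^2}. \tag{2}$$

*(i) If $\gamma<\gamma_c$, then $\mathcal X_V$ converges in distribution to the GOE bulk process ($\mathrm{Sine}_1$) of unit density. For a typical level, the largest share carried by one bond tends to $0$ in probability.*

*(ii) If $\gamma>\gamma_c$, then $\mathcal X_V$ converges in distribution to the Poisson process of unit density. For a typical level, the largest share tends to $1$ in probability.*

Throughout, $\ell=\log V$. The symbols $\lesssim$ and $\asymp$ hide constants independent of $V$. An estimate holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(V^{-D})$ for any prescribed $D$, with constants that may depend on $D$. We also use the graphs $K_n$ with $n=V+O(\ell^2)$ and the same $\mu$, to which all arguments apply unchanged. A hat marks a quantity computed with one specified bond deleted.

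## III. THE VERTEX SECULAR MATRIX

The analysis rests on the Green function $G(z)=-(h+z)^{-1}$, usually at $z=i\eta$, and on its column norms

$$r_j=\|Ge_j\|,\qquad p_j=\|Ge_j\|_1 .$$

Here $\|\cdot\|$ is the Euclidean norm, and $\operatorname{Im}G_{jj}=\eta r_j^2$. We write $|r|_1=\sum r_j$ and $|r|_2^2=\sum r_j^2$, and similarly for other sequences.

### A. Averages and fluctuations

The matrix $h_b(\theta)$ has nonnegative imaginary part when $\operatorname{Im}\theta>0$, and tends to $i\Pi_b$ at $i\infty$. The mean value theorem therefore gives the *averaging rule*: a bounded holomorphic function of $h_b$ is averaged over $\theta_b$ by replacing $h_b$ with $i\Pi_b$. In particular,

$$\mathbb E\,G(z)=(\mu-z-iv)^{-1}I. \tag{3}$$

The mean density of eigenvalues of $h$ on $[-\sqrt V,\sqrt V]$ is thus $(1+o(1))\rho$, where

$$\rho=V^2/(\pi\mu^2)\asymp\ell^{-2}.$$

The same is true after deleting a bond, or a row and its column.

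For the fluctuations, consider more generally $h^\flat+\sum_{b\in\mathcal B}h_b$, with $h^\flat$ fixed and real symmetric. The set $\mathcal B$ contains each bond independently with probability at least $1/2$, and we condition on it. We claim that for $\eta=\operatorname{Im}z\ge\ell^2$, w.o.p.,

$$|\operatorname{tr}G-\mathbb E\operatorname{tr}G|\lesssim \ell\,(\mathbb E\operatorname{tr}\operatorname{Im}G/\eta)^{1/2}+\ell^2/\eta. \tag{4}$$

Partition the bonds into $V$ matchings and reveal the phases one at a time, matching by matching. By the averaging rule, the conditional mean $G_n$ after $n$ steps is the Green function with every unrevealed $h_b$ replaced by $i\Pi_b$. Suppose that $d$ matchings follow the one containing the $n$th bond $b$. W.o.p. every vertex has at least $d/4-\ell^2$ later bonds in $\mathcal B$. The matrices inverted in $G_{n-1}$ and $G_n$ then have imaginary part at least $\eta_n$, with $\eta_n\gtrsim\eta+d$.

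The increment $G_n-G_{n-1}=G_{n-1}(h_b-i\Pi_b)G_n$ has rank at most two, so its trace is at most $4/\eta$ in modulus. By Cauchy–Schwarz,

$$|\operatorname{tr}(G_n-G_{n-1})|^2\le\eta_n^{-2}\operatorname{tr}(\Pi_b\operatorname{Im}G_{n-1})\;\operatorname{Im}\operatorname{tr}[h_b+(\Pi_b+h_b^2)G_n].$$

The block of $G_n$ on $b$ has the form $-(M+h_b)^{-1}$, and $h_b-h_b(M+h_b)^{-1}h_b=M-M(M+h_b)^{-1}M$. The last trace is therefore bounded and holomorphic in $\theta_b$, with mean $2i$.

The sum of $\eta_n^{-2}$ over the bonds at one vertex is $\lesssim1/\eta$. Garsia's inequality $\|\sum\mathbb E_{n-1}X_n\|_q\le q\|\sum X_n\|_q$ for $X_n\ge0$ [20] bounds the $L^q$ norm of the total conditional variance by $Cq\|\operatorname{tr}\operatorname{Im}G\|_q/\eta$. The martingale Rosenthal inequality [21], with constants $C\sqrt q$ for the variance term and $Cq$ for the largest increment, gives

$$\|\operatorname{tr}G-\mathbb E\operatorname{tr}G\|_{2q}\lesssim q\,(\|\operatorname{tr}\operatorname{Im}G\|_q/\eta)^{1/2}+q/\eta .$$

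Absorbing the fluctuation on the right and taking $q=\ell$ proves (4).

For $h$ itself we obtain, w.o.p.,

$$|r|_2^2\lesssim\ell^{-3}\quad(\eta=\ell^{5/2}),\qquad \eta|r|_2^2=(\pi+o(1))\rho\quad(\ell^5\le\eta\le\sqrt V). \tag{5}$$

### B. A typical level

Fix $b=(i,j)$. Let $\mathcal Y$ be the Schur complement of $\hat h$ on $\{i,j\}$, so that $-\mathcal Y^{-1}$ is a block of $\hat G(0)$. The dependence of $Z$ on $\theta_b$ is contained in the factor

$$\sin\theta_b\det(\mathcal Y+h_b)=(\det\mathcal Y-1)\sin\theta_b-\operatorname{tr}\mathcal Y\cos\theta_b-2\mathcal Y_{ij}. \tag{6}$$

For a real unit vector $e$ supported on $\{i,j\}$, the averaging rule shows that $e^T\hat G(0)e$ is a Cauchy variable. Its center and width are the real and imaginary parts of $(\mu-i(v-1))^{-1}$. Hence

$$\mathcal Y=-\mu(I+o(1))\quad\text{in probability}. \tag{7}$$

The discriminant of (6) is $(\det\mathcal Y+1)^2+(\mathcal Y_{ii}-\mathcal Y_{jj})^2$. By (7) and analyticity, there are almost surely two distinct roots, and neither is $0$ or $\pi$. In particular $Z$ has no repeated factor, and levels are almost surely simple.

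Define a law $\mathbb P^0$ by choosing $b$ uniformly, the other phases uniformly, and $\theta_b$ as either root with equal probability. Write $\mathbb P^0_E$ when $\mu$ is replaced by $\mu+E$. Put $a=\sum a_b$ and $q_b=a_b/a$. By first order perturbation theory, $(a_b)$ is the gradient of an eigenvalue of $h$, and so is normal to the surface $Z=0$. A change of variables gives three facts:

- Given $\theta$, the chosen bond is $b$ with probability $q_b$.
- A typical level has the law $\mathbb P^0$ reweighted by $L_b/\langle L\rangle$.
- For $F\ge0$,

$$\mathbb E\sum_{E\in\operatorname{spec}h}F(E,\theta)=\frac B\pi\int\mathbb E^0_E[F/a]\,dE. \tag{8}$$

Put $\bar a=B/(\pi\rho)=(1+o(1))\mu^2/2$. We claim that, uniformly for $|E|\le\ell^3$,

$$\mathbb E^0_E|\bar a/a-1|\to0,\qquad q_b=\|\Pi_b\varphi\|^2+o(1),\qquad\sum_{b'\text{ adjacent to }b}q_{b'}=o(1), \tag{9}$$

the last two in probability.

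By (7), at the two roots $\|h_b\|=(1+o(1))\mu$, and $\Pi_b\varphi$ is asymptotically parallel to $w_+$ or $w_-$ respectively. Thus $a_b=(1+o(1))\bar a\|\Pi_b\varphi\|^2$.

Call a bond *regular* if $\|h_b\|/\mu$ is within a fixed small $\epsilon$ of $1$ and no adjacent bond has this property. The chosen bond is regular with probability $1-o(1)$, since $V/\mu\to0$. By the first fact, the regular bonds carry a fraction $1-o(1)$ of $a$. They are disjoint, which gives the third claim and also $a\le(1+O(\epsilon))\bar a$. On the other hand, (3), (8) and Fatou's lemma give $\mathbb E_E^0[\bar a/a]\le1+o(1)$. The other two claims follow.

### C. Attaching a vertex

Fix the matrix $h'$ of $K_n$ and its Green function $G'=G'(i\eta)$, where $\ell^{5/2}\le\eta\le\sqrt V$. Whenever a vertex is attached, $r_j$ and $p_j$ for $j\ne0$ refer to $G'$. We assume $|r|_2=o(1/\ell)$, as is true w.o.p. in both cases of (5).

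Join a new vertex $0$ to all old vertices, with at most a bounded number of exceptions. The bond $(0,j)$ is labeled by $j$. We condition on $|\sin\theta_j|\ge V^{-10}$ for the new bonds. This preserves independence and changes probabilities by $O(V^{-9})$. Define

$$G^D=-(h'+\operatorname{diag}(c_j)+i\eta)^{-1},\qquad u_j=y_jG^De_j,\qquad u=\sum_ju_j,$$

$$Y=-\mu+i\eta+\sum_jc_j+y^Tu,\qquad J=(1+\|u\|^2)^{1/2}.$$

Components of a vector are written $u(j)$. The Schur complement formula gives the new Green function:

$$G=G^D+G_{00}(e_0+u)(e_0+u)^T,\quad G_{00}=-1/Y,\quad\operatorname{Im}Y=\eta J^2,\quad r_0=|G_{00}|J. \tag{10}$$

The shift $\theta_j\to\theta_j+\pi$ reverses $y_j$ and preserves $c_j$. Given the $c_j$, the vectors $u_j$ therefore carry independent fair signs.

**Dependence on one bond.** Let hats refer to deleting the bond $j$. Put $\theta=\theta_j$, $g=\hat G^D_{jj}$, $m=m_j=\hat u(j)$, and

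$$\xi=\sin\theta+g\cos\theta,\qquad\beta=(1+m^2)\cos\theta-2m-g\sin\theta,\qquad\zeta=\xi+\beta\hat G_{00}.$$

The rank one resolvent formula gives $Y=\hat Y-\beta/\xi$ and

$$u_j=\frac{\hat G^De_j}{\xi},\quad G^D=\hat G^D-\xi\cos\theta\,u_ju_j^T,\quad u=\hat u+(1-m\cos\theta)u_j,\quad G_{00}=\hat G_{00}\frac\xi\zeta. \tag{11}$$

Written out,

$$\zeta=(1-g\hat G_{00})\sin\theta+(\hat G_{00}+\hat G_{jj})\cos\theta-2\hat G_{0j}. \tag{12}$$

Both $\xi$ and $\zeta$ equal $\sin\theta+O(1/\eta)$ in the $C^1$ norm. Both exceed $V^{-C}$ in modulus, because $\xi=\sin\theta/(1+c_jG^D_{jj})$ and $|\zeta|\ge|\xi|/|\hat Y|$. With $\mathbb P_j,\mathbb E_j$ referring to $\theta_j$ alone, it follows that

$$\mathbb P_j(|\zeta|<t)\lesssim t,\qquad\mathbb E_j|\zeta|^{-1}\lesssim\ell,\qquad\mathbb P_j(|\zeta|<t)\le(2/\pi+o(1))t\ \text{ for }t=o(1). \tag{13}$$

The same holds for $\xi$. The last bound is an asymptotic equality if $t\gg\max_\theta|\operatorname{Im}\zeta|$.

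**The law of $G_{00}$.** Let $\tilde{\mathbb P}$ be the probability law with density proportional to $|G_{00}|$. Define

$$\nu_V(I)=\mu\,\mathbb E\big[|G_{00}|;\ \ell^{-1}\log|Y|\in I\big],\qquad\nu=\delta_1+\omega\,\mathbf 1_{[0,1]}ds,\qquad\omega=\frac2{\pi\gamma}.$$

The measures $\nu_V$ have uniformly bounded support. Every limit point $\nu_\infty$ satisfies

$$\delta_1\le\nu_\infty\le\nu,\qquad\text{and}\quad\nu_\infty=\nu\text{ on }(2\alpha,1]\ \text{ if }\ \tilde{\mathbb P}(\operatorname{Im}Y>V^\alpha)=o(1/\ell). \tag{14}$$

In particular $\mathbb E|G_{00}|\asymp1/\mu$.

To prove (14), let $Y^\sharp=\operatorname{Re}Y+\mathsf C\operatorname{Im}Y$, with $\mathsf C$ an independent standard Cauchy variable. By the averaging rule, $Y^\sharp$ is exactly Cauchy, with center $-\mu$ and width $(1+o(1))V$. Direct integration shows that the analogue of $\nu_V$ for $Y^\sharp$, restricted to $|Y^\sharp|\ge1$, tends to $\nu$. Since $Y^\sharp/\mu\to-1$ in probability, so does $Y/\mu$. This gives the lower bound.

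The event $\operatorname{Im}Y\ge|Y|/\sqrt\ell$ contributes at most $\mu\sqrt\ell\,\mathbb E\operatorname{Im}G_{00}\lesssim\ell^{-1/2}$ to $\nu_V$. On its complement, $Y^\sharp=(1+o(1))Y$ with conditional probability $1-o(1)$. This gives the upper bound.

For the last assertion, the conditional density of $Y^\sharp$ at $t$ is $\operatorname{Im}Y/(\pi|t-Y|^2)$. Consequently

$$\mathbb E\big[|Y^\sharp|^{-1};\ |Y^\sharp|\ge1,\ |Y^\sharp-Y|>V^{2\alpha}\ \big|\ Y\big]\lesssim\frac{\ell}{|Y|}\big(V^{-\alpha}+\mathbf 1_{\operatorname{Im}Y>V^\alpha}\big).$$

The mean of the right side is $o(1/\mu)$, as required.

**Decoupling.** Let $N$ be a seminorm and $n_j=N(G'e_j)$. For $\mathbb E^*$ equal to either $\mathbb E$ or $\tilde{\mathbb E}$,

$$\mathbb E^*N(G^De_j-G'e_j)\lesssim\ell|n|_2r_j,\qquad\mathbb E^*N(u_j)\lesssim\ell\,(n_j+\ell|n|_2r_j). \tag{15}$$

Indeed, $\psi=G^De_j$ satisfies $\psi=G'e_j+\sum_kc_k\psi(k)G'e_k$. By (11) for the bond $k$,

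$$|G_{00}\psi(k)|=|\hat G_{00}\hat\psi(k)|\,|\sin\theta_k|/|\zeta|.$$

Since $|\zeta|\le2$, (13) implies $\tilde{\mathbb E}|c_k\psi(k)|\lesssim\ell\,\tilde{\mathbb E}|\psi(k)|$. Cauchy–Schwarz gives $\tilde{\mathbb E}N(\psi-G'e_j)\lesssim\ell|n|_2\tilde{\mathbb E}\|\psi\|$. The choice $N=\|\cdot\|$ shows that $\tilde{\mathbb E}\|\psi\|\le2r_j$, and the first inequality follows.

The second follows from $|G_{00}|N(u_j)=|\hat G_{00}|N(\hat G^De_j)/|\zeta|$, from (13), and from the first inequality with the bond $j$ deleted. For $\mathbb E$, omit the weights and replace $\zeta$ by $\xi$.

Finally, (11) gives $G_{j0}=\hat G_{00}(m\sin\theta+g)/\zeta$, so $\mathbb E_j|G_{j0}|\gtrsim|\hat G_{00}m|$. With Cauchy–Schwarz and (15),

$$\sum_jr_j\,\mathbb E|\hat G_{00}m_j|\lesssim|r|_2\,\mathbb Er_0\lesssim|r|_2(1+\ell|r|_1)/\mu. \tag{16}$$

### D. The transfer operator

We shall find that a column of norm $V^{-x}$ produces new columns of norm $V^{-x'}$ according to the operator

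$$(\mathcal K_\Delta f)(x)=\omega\int_0^1\nu\big([\max(x,x')+\Delta,\ x+x'-\Delta]\big)f(x')\,dx',\qquad 0\le x\le1. \tag{17}$$

Here $\Delta\ge0$ is a safety margin. The kernel of $\mathcal K_0$ is

$$\omega\,\mathbf 1_{x+x'\ge1}+\omega^2\min(x,x',1-x,1-x').$$

Hence $\mathcal K_0f(0)=0$ and $(\mathcal K_0f)'(x)=\omega f(1-x)+\omega^2\int_x^{1-x}f$. Substitution shows that

$$\mathcal K_0f_*=f_*\qquad\text{for}\qquad f_*(x)=\sin\frac{2\pi x}3,\quad\omega=\frac{2\pi}{3\sqrt3}. \tag{18}$$

This value of $\omega$ corresponds to $\gamma=\gamma_c$.

If $\gamma>\gamma_c$, then $\mathcal K_0f_*\le(\gamma_c/\gamma)f_*$, and $\mathcal K_01\lesssim f_*$. Let $f$ be $f_*$ plus a small positive constant, extended by constants outside $[0,1]$. For some $\epsilon_0>0$,

$$\mathcal K_0f\le(1-2\epsilon_0)f. \tag{19}$$

If $\gamma<\gamma_c$, let $f=f_*\mathbf 1_{[\sqrt\Delta,\,1-2\Delta]}$. On its support, $\mathcal K_\Delta f\ge(\gamma_c/\gamma)f-O(\Delta)$ and $f\gtrsim\sqrt\Delta$. For small fixed $\Delta$ and some $\epsilon_0>0$,

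$$\mathcal K_\Delta f\ge(1+2\epsilon_0)f. \tag{20}$$

In either case put $\Phi(r)=r\,f(-\ell^{-1}\log r)$.

## IV. POISSON STATISTICS

In this section $\gamma>\gamma_c$ and $\eta=\ell^{5/2}$. We first bound the columns of $G$, then localize the wave functions, and finally identify the level process.

### A. Contraction

We show that, conditionally on $G'$,

$$\mathbb E\,\Phi(r_0)\le\frac C\mu+\frac{1-\epsilon_0}V\sum_j\Phi(r_j). \tag{21}$$

Put $T_j=\|u_j\|$. Hoeffding's inequality in Hilbert space [21], applied to the signs, shows that w.o.p., for all $\tau$,

$$\|u\|\le\sum_{T_j>\tau}T_j+\ell\Big(\sum_{T_j\le\tau}T_j^2\Big)^{1/2}.$$

Take $\tau=J/\ell^4$ and use $J\le1+\sum T_j$. This gives

$$J\le2+\ell^{-1}\sum_jT_j+\sum_{j\in\mathcal D}T_j,\qquad\mathcal D=\{j:\ \ell^{-4}\le T_j/J\le\ell^4\}.$$

(If some $T_j$ exceeds $\ell^4J$, the inequality is immediate.) By (15), the first two terms contribute $O((1+|r|_1)/\mu)$ to $\mathbb E\Phi(r_0)$. Since $f$ is positive and Lipschitz, the third contributes at most

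$$(1+o(1))\sum_j\mathbb E\big[\Phi(|G_{00}|T_j);\ T_j\ge\ell^{-4},\ |G_{00}|T_j^2\le\ell^8\big]. \tag{22}$$

The restrictions come from $J\ge1$ and $|G_{00}|J^2\le1$.

With $\hat r=\|\hat G^De_j\|$, we have $T_j=\hat r/|\xi|$ and $|G_{00}|T_j=|\hat G_{00}|\hat r/|\zeta|$. By (13) and (15) we may restrict to $\hat r=(1+o(1))r_j$. By (16) we may further restrict to $|m|\le1/10$. The ranges $|\zeta|\ge1/\ell$ and $1/4\le|\zeta/\hat G_{00}|\le4$ contribute only $O(\log\ell)$ to $\mathbb E_j|\zeta|^{-1}$, and we drop them too. The total cost is $o(1/\mu+|r|_1/V)$.

In the remaining range $1/2\le|\beta|\le2$, so

$$|\xi|\asymp\max(|\zeta|,|\hat G_{00}|). \tag{23}$$

The first restriction in (22) gives $\max(|\zeta|,|\hat G_{00}|)\lesssim\ell^4r_j$. We also have $|\zeta|\gtrsim\ell^{-8}r_j^2$. If $|\zeta|>4|\hat G_{00}|$, this follows from $|\xi|\ge|\cos\theta|\,\eta\hat r^2$. Otherwise it follows from the second restriction, which reads $|\hat G_{00}|\hat r^2\le\ell^8|\xi\zeta|$.

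Introduce exponents by

$$r_j=V^{-x},\qquad|\hat G_{00}|=V^{-s},\qquad|\hat G_{00}|r_j/|\zeta|=V^{-x'}. \tag{24}$$

The bounds just found say that $\max(x,x')-o(1)\le s\le x+x'+o(1)$. By (13) and integration by parts, the weight $|\zeta|^{-1}d\mathbb P_j$ gives an interval $I$ of values of $x'$ a mass at most $(2\ell/\pi)(|I|+o(1))$. Now average over $s$ using (14), and note that $2\ell/(\pi\mu)=(\omega+o(1))/V$. The $j$th term of (22) is at most

$$\frac{r_j}V\big[(\mathcal K_0f)(\min(x,1))+o(1)\big].$$

Together with (19), this proves (21).

The vertices of $K_{n+1}$ are exchangeable. By (5) and (21), the means $\phi_n=\mathbb E\Phi(r_1)$ on $K_n$ satisfy $\phi_{n+1}\le C/\mu+(1-\epsilon_0)\phi_n$ for $n<V$. They are bounded, so iteration from $n=V-\lfloor\ell^2\rfloor$ yields

$$\mathbb E\,r_j\lesssim1/\mu\quad\text{on }K_{V-1}. \tag{25}$$

### B. The wave functions

Delete a bond $b$ from $K_V$ and regard one of its ends as the new vertex. By (13), (15) and (25), $\sum_j\mathbb P(T_j>t)\lesssim1/(\ell t)$. It follows that

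$$\mathbb E\sum_j\min(1,\ell^2T_j^2/K^2)\lesssim1/K.$$

Averaging over the signs shows that $\ell\|u\|$ is bounded in probability.

Setting $\eta=0$ multiplies $\|u\|$ by at most $1+\eta\|G^D(0)\|$. By the bound on the mean density, $\|G^D(0)\|=O(\rho)$ in probability. So at $\eta=0$ we have $\|u\|=O(\ell^{-1/2})$ in probability.

With (7), this gives $\mu\hat G(0)e_i=e_i+o(1)$ at both ends of $b$. Under $\mathbb P^0$ we have $\varphi=\hat G(0)h_b\varphi$, and hence $\|\Pi_b\varphi\|\to1$. By (9), $q_b\to1$. This is the assertion about wave functions in (ii).

### C. Level statistics

Couple the process $\mathcal X^0$ seen from a typical level with $\mathcal X_V$ by resampling only the chosen phase $\theta_b$. Let $\mathcal Y(\kappa)$ be the Schur complement at the phases $\theta+\kappa L$. At both roots,

$$(\Pi_b\varphi)^T\mathcal Y'(0)\,\Pi_b\varphi=\sum_{b'\ne b}L_{b'}a_{b'}=o(\mu^2).$$

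The two vectors $\Pi_b\varphi$ are asymptotically orthonormal, and $\mathcal Y'(0)\ge0$. Hence $\|\mathcal Y'(0)\|=o(\mu^2)$.

The function $\mathcal Y(\kappa)$ has nonnegative imaginary part in the upper half plane. Its Herglotz representation gives

$$\|\mathcal Y(\kappa)-\mathcal Y(0)\|\le\|\mathcal Y'(0)\|\,|\kappa|^2/\operatorname{Im}\kappa .$$

Take $\kappa=z/\bar d$, with $z$ in a compact subset of the upper half plane. The right side is then $o(\mu^2/\bar d)$.

At a root, $\mathcal Y(0)+h_b$ has eigenvalues $0$ and $-(1+o(1))\mu$. The determinant in (6) is therefore $-(1+o(1))\mu\bar aL_b\kappa$. For the resampled phase it is $(1+o(1))\mu^2$. In both cases the sine is constant up to a factor $1+o(1)$. The ratio of the two secular functions is thus a constant times $z(1+o(1))$, locally uniformly and in probability.

Both secular functions are real, of exponential type, and have only real zeros. The imaginary parts of their logarithmic derivatives show that

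$$\sum_{t\in\mathcal X^0}F(t)-F(0)-\sum_{t\in\mathcal X_V}F(t)\to0 \tag{26}$$

in probability for $F(t)=\operatorname{Im}(t-z)^{-1}$. Linear combinations of these functions approximate every $F\in C_c(\mathbb R)$ in the norm $\sup(1+t^2)|F(t)|$. The sums of $(1+t^2)^{-1}$ are tight, by stationarity and (26). So (26) holds for all $F\in C_c(\mathbb R)$.

For $F\ge0$ put $\mathcal L(s)=\mathbb E\exp(-s\sum_{\mathcal X_V}F)$. The Campbell formula, stationarity and (26) give

$$\mathcal L'(s)=-\mathcal L(s)\int Fe^{-sF}+o(1).$$

Hence $\mathcal L(1)\to\exp(-\int(1-e^{-F}))$, the Laplace functional of the Poisson process. Part (ii) is proved.

## V. DELOCALIZATION

From now on $\gamma<\gamma_c$. Take $f$ and $\Delta$ from (20), and put $\eta=V^{\Delta/200}$ and $R=\eta^{10}$. By (5) we may assume $|r|_2\le\eta^{-1/2}$. The aim is to exclude eigenvectors of $h$ which have a large component and an eigenvalue near zero.

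### A. Growth

We first show that on $K_V$,

$$\mathbb P(|p|_1\le R)\lesssim1/V. \tag{27}$$

For $V\le n\le V+\ell^2$ put $t_n=1+(n-V)/\ell^2$. Call $K_n$ *quiet* if

$$|r|_1\le t_nR,\qquad|p|_2\le t_nR,\qquad|p|_1\le t_nR^3 .$$

Call the vertex $j$ *active* if $\Phi(r_j)>0$ and $p_j\le t_nR^4r_j$. Define

$$M_n=\mathbb E\Big[\sum_{j\text{ active}}\Phi(r_j);\ K_n\text{ quiet}\Big]\le2R .$$

We shall prove

$$M_{n+1}\ge(1+\epsilon_0)M_n-O(V^{-8}),\qquad M_{V+1}\gtrsim\ell^{-1}\mathbb P(|p|_1\le R)-O(V^{-8}). \tag{28}$$

Iterating the first inequality forces $M_{V+1}\lesssim V^{-8}$, and (27) follows.

Fix a quiet $K_n$ and an active vertex $j$. Attach the new vertex by all bonds except $j$. By (15) and Markov's inequality, the following hold with probability $1-o(1/\ell)$ under the law weighted by $|\hat G_{00}|$:

$$\|\hat G^De_j-G'e_j\|\le\eta^{-1/4}r_j,\qquad\|\hat G^De_j-G'e_j\|_1\le R^2r_j,\qquad\sum_k|\hat u_k(j)|\le R^5r_j, \tag{29}$$

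$$\sum_k\|\hat u_k\|\le R^2,\quad\sum_k\|\hat u_k\|_1\le R^{7/2},\quad\sum_kp_k\|\hat u_k\|\le\eta^{-1/4}R,\quad\sum_kp_k\|\hat u_k\|_1\le R^{5/2}. \tag{30}$$

The last bound in (29) uses $N(\psi)=|\psi(j)|$, for which $|n|_1=p_j$ and $|n|_2=r_j$. It implies $m=o(1)$. Also $\operatorname{Im}\hat Y\le R^5$, so the equality in (14) holds with $\alpha=\Delta/4$.

The symmetric matrix $\hat G^D-G'$ equals $-\sum_k\cos\theta_k\,G'e_k\hat u_k^T$. Apply (30) to this expression and to its transpose. In passing from $G'$ to $\hat G^D$, the quantities $|r|_1$ and $|p|_2$ grow by at most $\eta^{-1/4}R$, and $|p|_1$ grows by at most $R^{5/2}$.

Now add the bond $j$. In the notation (24), retain the phases $\theta_j$ for which

$$x'\in\operatorname{supp}f,\qquad\max(x,x')+\Delta\le s\le x+x'-\Delta,\qquad|\zeta/\hat G_{00}|\notin[1/4,4].$$

Then $|\hat G_{00}|\le V^{-\Delta}r_j$ and $V^\Delta r_j^2\le|\zeta|\le V^{-\Delta}r_j$. Relation (23) holds, so $T_j=\|u_j\|\gtrsim V^\Delta=R^{20}$. There are three consequences.

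1. *The new vertex is active.* By (11), $u_j$ dominates $u$. Thus $r_0=(1+o(1))V^{-x'}$ and
$$p_0/r_0\le(t_nR^4+R^2)(1+O(\eta^{-1/4}))\le t_{n+1}R^4 .$$
We discard values of $x'$ within $o(1)$ of the ends of $\operatorname{supp}f$.

2. *The new graph is quiet.* By (10) and (11), the absolute values of the entries of $G-\hat G^D$ sum to at most
$$CR^8T_j^2(|\xi|+|G_{00}|)\lesssim R^8r_j^2/|\zeta|=o(1).$$

3. *The events for different $j$ are disjoint.* For $k\ne j$ we have $u_k=\hat u_k-\cos\theta_j\,\hat u_k(j)u_j$. Hence $T_k=o(T_j)$, and $j$ is the unique maximizer of $T_k$.

It remains to compute the weight of these events. We have $\|\hat Ge_0\|\le r_j$ and $\|\hat Ge_j\|\le2r_j$, so (12) gives $|\operatorname{Im}\zeta|\lesssim\eta r_j^2$ for all $\theta_j$. The last bound in (13) is therefore an asymptotic equality in the retained range. With (14), the contribution of $j$ to $\mathbb E\Phi(r_0)$ is at least

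$$\frac{r_j}V\big[(\mathcal K_\Delta f)(x)-o(1)\big].$$

Sum over active $j$, and use (20) and the exchangeability of the $n+1$ vertices. This proves the first inequality in (28).

For the second, start from $|p|_1\le R$ and attach all bonds at once. With $\tilde{\mathbb P}$-probability bounded below, (30) holds without hats and $V^{1/3}\le|Y|\le V^{1/2}$. By (10), the new graph is then quiet, the new vertex is active, and $\Phi(r_0)\gtrsim|G_{00}|$. Since $V\,\mathbb E|G_{00}|\asymp1/\ell$, the inequality follows.

### B. Small values are unlikely

We next pass from a sum over columns to a single bond. Attach the vertex $0$ to all old vertices but one, chosen uniformly and labeled $1$. In this subsection $G$ is the Green function of the resulting graph, and $w_\pm=e_0\pm e_1$.

Let $N$ be $\|\cdot\|$ or $\|\cdot\|_1$, and assume

$$|n|_2(1+|r|_1)\le\eta^{-1/4}|n|_1. \tag{31}$$

We claim that for $10\le K\le\eta^{1/10}$, conditionally on $G'$,

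$$\mathbb P\Big(\min_\pm N(Gw_\pm)\le\frac{|n|_1}{2K^3\mu}\Big)\lesssim\frac1K. \tag{32}$$

Put $\tau=|n|_1/K^2$. On the old vertices, (10) gives

$$Gw_\pm=G_{00}\big[(1\pm u(1))u\mp YG^De_1\big].$$

The law of $Y^\sharp$ shows that $|G_{00}|\ge1/(K\mu)$ with probability $1-O(1/K)$.

Let $\bar Y$ be the average of $Y$ over the signs. Then $Y-\bar Y=\sum_jm_j/\xi_j$. By (15), $\mathbb E|m_j|\lesssim\ell^2\sqrt V\,r_j$, and likewise for $u(1)$. Since $|r|_1\le\sqrt{V/\eta}$,

$$\mathbb E|u(1)|\lesssim\frac{\ell^2}{\sqrt\eta},\quad\mathbb E|Y-\bar Y|\lesssim\frac{\ell^3V}{\sqrt\eta},\quad\mathbb EN(u)\lesssim\ell|n|_1,\quad\mathbb EN(G^De_1)\lesssim\frac{|n|_1}V.$$

With probability $1-O(\eta^{-1/9})$, the bracket therefore differs from $u\mp\bar YG^De_1$ by at most $\eta^{-1/4}|n|_1\le\tau/2$.

The vector $\bar YG^De_1$ does not depend on the signs. We use Kleitman's theorem [22]: if $M$ terms of a randomly signed sum in a normed space have norm above $2\tau$, the sum lies in a given ball of radius $\tau$ with probability at most $M^{-1/2}$. So it suffices to find $\gtrsim K^2$ indices with $N(u_j)>2\tau$.

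Put $s_j=n_j/(20\tau)$. These numbers are small by (31), and their sum is $K^2/20$. Indices with $s_j<\eta r_j^2$ contribute at most $1$ to this sum. We discard them, along with $j=1$. For the others, the events

$$|\sin\theta_j+\operatorname{Re}G'_{jj}\cos\theta_j|\le s_j$$

are independent and have probability $\asymp s_j$. With probability $1-O(K^{-2})$, at least $cK^2$ of them occur, for a constant $c>0$.

Such an event implies $|\xi_j|\le3s_j$ and $N(u_j)>2\tau$, provided that $|g-G'_{jj}|\le s_j$ and $N(\hat G^De_j)\ge n_j/2$. These two conditions do not involve $\theta_j$. By (15), they fail with probability $\lesssim\ell r_j^2/s_j+\ell|n|_2r_j/n_j$. The expected number of lost indices is $\lesssim K^2\ell\eta^{-1/4}$. This proves (32).

### C. Excluding resonant vertices

We return to $K_V$, with hats referring to the deletion of a bond $b$. By symmetry of $G'$ we have $p_j\le|r|_1$, and so $|p|_2^2\le|p|_1|r|_1$.

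By (27) for $K_{V-1}$, we may assume $|p|_1>\eta^{10}$. If $|r|_1\le\eta^3$, then (31) holds for $\|\cdot\|_1$. Otherwise it holds for the smaller norm $\|\cdot\|$. In either case (32) gives

$$\mathbb P\big(\min_\pm\|\hat Gw_\pm\|_1\le\eta^2/\mu\big)\lesssim\eta^{-1/10}. \tag{33}$$

Let $1\le\eta'\le\eta$, and let $K\le\eta$ be a positive power of $V$. Evaluate the Green functions at $i\eta'$, and call the vertex $i$ *resonant* if $|G_{ii}|\ge1/(\eta'K)$. We claim that w.o.p. each resonant $i$ lies on a bond $b=(i,j)$ such that, for one of the vectors $w=w_\pm$,

$$\|\hat Gw\|\lesssim K^4/\mu,\qquad\|\hat Gw\|_1\lesssim\eta'K^4(p_i+\hat p_i+\hat p_j)/\mu,\qquad\theta_b\in\Theta_b. \tag{34}$$

Here $\Theta_b$ is determined by the other phases and has measure $\lesssim\eta'K^8/\mu^2$.

To see this, put $\psi=\eta'Ge_i$. Then $\|\psi\|\le1$, $|\psi(i)|\ge1/K$ and $(h+i\eta')\psi=-\eta'e_i$. The terms $h_b$ with $|y_b|\le V/K^3$ are independent and centered, with matrix variance $\lesssim V^2/K^3$. By the matrix Bernstein inequality [23], their sum has norm $o(V/K)$ w.o.p. At most $K^3$ other bonds meet any vertex, w.o.p.

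The $i$th equation therefore forces one bond at $i$ to satisfy

$$h_b\psi=Iw+I'w',\qquad|I|\gtrsim\mu/K^4,\qquad|I'|\le1,$$

where $\{w,w'\}=\{w_+,w_-\}$. The identity

$$I\hat Gw=\psi-\eta'\hat Ge_i-I'\hat Gw'$$

gives the two norm bounds. By (1), $w^T\psi/I$ equals $2\cot(\theta_b/2)$ or $-2\tan(\theta_b/2)$. The same identity places this number within $O(\eta'K^8/\mu^2)$ of $w^T\hat Gw$, which defines $\Theta_b$.

We apply (34) twice. Put $K_1=\eta^{1/400}$.

First take $\eta'=\eta$ and $K=K_1^3$, and suppose that $|r|_1\le K_1$. By (5), the vertices with $r_i\ge\rho/(\eta K_1)$ contribute at least $\rho$ to $\eta|r|_2^2$. Each contributes at most $1/\eta$, so there are at least $\rho\eta$ of them. All are resonant and have $p_i\le K_1$.

Each associated bond satisfies either $\hat p_i+\hat p_j>\eta^{1/4}$ or the event in (33). The former has probability $\lesssim1/\eta$, since $\mathbb E\hat p_i^2\le V\,\mathbb E\hat r_i^2\le1/\eta$ by (3). Both events are independent of $\theta_b$. The expected number of such bonds with $\theta_b\in\Theta_b$ is therefore $\lesssim\rho\eta K_1^{24}\eta^{-1/10}$. Markov's inequality gives

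$$\mathbb P(|r|_1\le K_1)\lesssim K_1^{-16}.$$

Use this for $K_{V-1}$, and apply (32) with $N=\|\cdot\|$ and $K=K_1^{1/6}$. Since $\|\hat G(i\eta')w\|$ decreases in $\eta'$,

$$\mathbb P\Big(\min_\pm\|\hat G(i\eta')w_\pm\|\le\frac{\sqrt{K_1}}{2\mu}\Big)\lesssim K_1^{-1/6},\qquad0\le\eta'\le\eta. \tag{35}$$

Next take $\eta'=1$ and $K=K_1^{1/100}=:V^\delta$. By (34) and (35), a resonant vertex exists with probability $\lesssim K^8K_1^{-1/6}$. Hence

$$\mathbb P\big(\max_k|G_{kk}(i)|\ge V^{-\delta}\big)\to0. \tag{36}$$

Finally, under $\mathbb P^0$ we have $\varphi=\hat G(0)(Iw+I'w')$, with $|I|\asymp\mu\|\Pi_b\varphi\|$ and $|I'|\le\|\Pi_b\varphi\|$. Also $\|\hat G(0)\|=O(\rho)$ in probability. So (35) gives $\|\Pi_b\varphi\|\to0$. Replacing $\mu$ by $\mu+E$ and using (9), we find

$$\mathbb E^0_E\sum_{b'}q_{b'}^2=\mathbb E^0_E\,q_b\to0\qquad\text{uniformly for }|E|\le\ell^3. \tag{37}$$

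This is the assertion about wave functions in (i).

## VI. RANDOM MATRIX STATISTICS

The bound (36) allows us to insert a GOE component into $h$. This determines the statistics of its eigenvalues, which we then transfer to the wavenumbers.

### A. A Gaussian component

Put $\varepsilon=\delta/500$. Mark each bond independently with probability $V^{-\varepsilon}$. Let $W_b=y_b$ if $b$ is marked and $|y_b|\le V^{2\varepsilon}$, and let $W_b=0$ otherwise. Then $\sigma^2:=\mathbb EW_b^2\asymp V^\varepsilon$. Define

$$S_b=e_ie_j^T+e_je_i^T,\qquad X_b=h_b-W_bS_b,\qquad X=\sum_bX_b-\mu I.$$

Let $\mathcal W$ be an independent GOE matrix with off-diagonal variance one. We show that for real $\phi\in C_c^\infty(\mathbb R)$,

$$\mathbb E\,e^{i\operatorname{tr}\phi(\rho h)}-\mathbb E\,e^{i\operatorname{tr}\phi(\rho(X+\sigma\mathcal W))}\to0. \tag{38}$$

As in [24], we build a cutoff into the observable. For a symmetric matrix $H$ with Green function $G$, set

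$$\Gamma_k=\frac1V+\sum_{0\le n\le\log_2V}\operatorname{Im}G_{kk}(i2^n),\qquad\Sigma(H)=V^{-\varepsilon}\sum_k\Gamma_k+V^{200\varepsilon}\sum_k\Gamma_k^2 .$$

We have $\operatorname{Im}G_{kk}(i2^n)\le\min(2^n\operatorname{Im}G_{kk}(i),2^{-n})$. Hence (3) and (36) give $\Sigma(h)\to0$ in probability. Let

$$F(H)=\chi(\Sigma(H))\,e^{i\operatorname{tr}\phi(\rho H)},$$

where $0\le\chi\le1$ is smooth, equals $1$ on $[0,1/2]$, and vanishes on $[1,\infty)$.

The spectral theorem gives $|G_{kl}(it)|\lesssim\sqrt{\Gamma_k\Gamma_l}$ for $t\ge1$. For bounded $z$, the entries of $(\rho H-z)^{-1}$ and of its square obey the same bound, up to powers of $\ell$ and $1/|\operatorname{Im}z|$. Differentiate the resolvents, using the Helffer–Sjöstrand formula for $\phi$. For $n\le3$ and symmetric $P_1,\dots,P_n$, this gives

$$|\partial_{P_1}\cdots\partial_{P_n}F|\le V^\varepsilon\,\mathbf 1_{\Sigma\le1}\prod_{m=1}^n\sum_{k,l}|(P_m)_{kl}|\sqrt{\Gamma_k\Gamma_l}. \tag{39}$$

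When $\Sigma\le2$ we have $\max\Gamma_k\lesssim V^{-100\varepsilon}$. The same differentiation shows that a perturbation of size $O(V^{50\varepsilon})$ on one bond then changes every $\Gamma_k$ by a factor $1+o(1)$.

Let $H_t$ be obtained from $h$ by replacing each $W_b$ with $\sigma\mathcal W_b$, independently with probability $t$. Put $D_b=\Gamma_i\Gamma_j\mathbf 1_{\Sigma\le2}$, evaluated at $H_t$, so that $\sum_bD_b\lesssim V^{2\varepsilon}$. Let $H^b$ be $H_t$ with all terms belonging to $b$ removed. Then

$$\frac d{dt}\mathbb EF(H_t)=\sum_b\mathbb E\big[F(H^b+X_b+\sigma\mathcal W_bS_b)-F(H^b+X_b+W_bS_b)\big].$$

Expand about $H^b+X_b$. The first order terms vanish by sign symmetry. By (39), the third order remainders add up to $O(V^{-91\varepsilon})$. The second order term for $b$ is

$$\tfrac12\mathbb E\big[(\sigma^2-W_b^2)\,\partial_{S_b}^2F(H^b+X_b)\big].$$

On the event $|y_b|\le V^{50\varepsilon}$, we may omit $X_b$ at a cost $O(V^{-45\varepsilon})\mathbb ED_b$. The expectation then factorizes, and

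$$\mathbb E\big[\sigma^2-W_b^2;\ |y_b|\le V^{50\varepsilon}\big]=O(V^{-49\varepsilon}).$$

These terms add up to $O(V^{-43\varepsilon})$.

The bonds with $|y_b|>V^{50\varepsilon}$ form a random graph of density $\lesssim V^{-50\varepsilon}$. By Chernoff's inequality and a union bound, w.o.p. any two sets of $n_1$ and $n_2$ vertices are joined by $\lesssim V^{-50\varepsilon}n_1n_2+\ell(n_1+n_2)$ such bonds. Integrating over the level sets of $\Gamma$ bounds the sum of their $D_b$ by $O(V^{-48\varepsilon})$. Their contribution is thus $O(V^{-46\varepsilon})$.

Adding the diagonal of $\sigma\mathcal W$ by Gaussian interpolation costs $O(\sigma^2V^\varepsilon V^{-200\varepsilon})$. Hence $\mathbb EF(h)-\mathbb EF(X+\sigma\mathcal W)\to0$. The case $\phi=0$ shows that the cutoff can be removed for both matrices, and (38) follows.

### B. The spectrum of the secular matrix

Condition on the marks and on the marked phases. Then $\mathbb E\operatorname{tr}G_X(z)$ is obtained by replacing each unmarked $h_b$ with $i\Pi_b$. Now replace the marked $X_b$ with $i\Pi_b$ as well, one at a time. Every vertex has at least $V/2$ unmarked bonds w.o.p., so each replacement changes the trace by $\lesssim\min(1/V,|y_b|/V^2)$. The sum of these bounds has mean $\lesssim\ell V^{-\varepsilon}$.

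With (4) and a grid of values of $z$, we find that with probability $1-o(1)$,

$$\operatorname{tr}G_X(z)=\frac V{\mu-z-iv}+o(\rho)\qquad\text{for }|z|\le V,\ \operatorname{Im}z\ge\ell^5 .$$

Every interval $I\subset[-\sqrt V,\sqrt V]$ with $|I|\ge\ell^6$ therefore contains $(1+o(1))\rho|I|$ eigenvalues of $X$. Also $[-t,t]$ contains $O(t)$ eigenvalues for all $t\ge\ell^6$. Fix such an $X$.

Put $T=V^{10\varepsilon}$. In an eigenbasis write $X=X_1\oplus X_2$, where $X_1$ has the $n=(2+o(1))\rho T$ eigenvalues in $[-T,T]$. Then $\operatorname{tr}|X_2|^{-1}\lesssim\ell$ and $\operatorname{tr}X_2^{-2}\lesssim1/T$. The matrix $\mathcal W$ is still GOE in this basis. The estimates below hold with probability $1-o(1)$.

Chevet's inequality [23] gives

$$\mathbb E\,\big\||X_2|^{-1/2}\sigma\mathcal W_{22}|X_2|^{-1/2}\big\|\lesssim\sigma\sqrt{\ell/T}=o(1).$$

For $|E|\le\ell^3$, the matrix $A(E)=(X_2+\sigma\mathcal W_{22}-E)^{-1}$ therefore has operator norm $\lesssim1/T$, Hilbert–Schmidt norm $\lesssim T^{-1/2}$, and trace norm $\lesssim\ell$. Eliminating the second block leaves

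$$H_{\rm eff}(E)=X_1+\sigma\mathcal W_{11}-\sigma^2\mathcal W_{12}A(E)\mathcal W_{21}.$$

Here $\|H_{\rm eff}(E)-H_{\rm eff}(0)\|\lesssim\sigma^2\ell^3\|A(0)\mathcal W_{21}\|^2\lesssim\sigma^2\ell^4/T=o(1)$. By Sylvester's law of inertia, the eigenvalues of $X+\sigma\mathcal W$ in this window agree with those of $H_{\rm eff}(0)$ up to $o(1)$.

Write $H_{\rm eff}(0)=TH_0+\sigma\mathcal W_{11}$, with $H_0$ independent of $\mathcal W_{11}$. The Hanson–Wright inequality [23] gives

$$TH_0=X_1-E_0I+P,\qquad|E_0|\lesssim\sigma^2\ell,\qquad\max|P_{kl}|\lesssim\sigma^2\ell/\sqrt T\asymp\ell V^{-4\varepsilon}.$$

For $\operatorname{Im}z\ge\ell^6$, the diagonal matrix $G_1=(X_1-E_0-z)^{-1}$ satisfies $\operatorname{tr}|G_1|\lesssim\rho\ell$. Hence $\||G_1|^{1/2}P|G_1|^{1/2}\|\le\max|P_{kl}|\operatorname{tr}|G_1|\lesssim V^{-3\varepsilon}$, and $P$ changes the trace of the resolvent by $O(V^{-3\varepsilon})$. The function $m_0(z)=n^{-1}\operatorname{tr}(H_0-z)^{-1}$ thus satisfies

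$$\operatorname{Im}m_0(z)=\frac12\operatorname{Im}\int_{-1}^1\frac{dx}{x-z}+o(1),\qquad|m_0(z)|\lesssim\ell, \tag{40}$$

for $|\operatorname{Re}z|\le n^{-0.1}$ and $n^{-0.95}\le\operatorname{Im}z\le10$.

We use the following case of Theorem 2.2 of [19].

> *Let $H_0$ be a deterministic symmetric $n\times n$ matrix of bounded norm, with $\operatorname{Im}m_0$ bounded above and below by positive constants on the domain of (40). Let $t=n^{-0.9+o(1)}$, and let $m_t$ be the solution of $m_t(z)=m_0(z+tm_t(z))$ with positive imaginary part. Then the correlation functions of $H_0+\sqrt{t/n}\,\mathcal W_{11}$ at $0$, rescaled by the density $n\operatorname{Im}m_t(i0)/\pi$, converge against smooth compactly supported test functions to those of the GOE bulk.*

In our case $t=\sigma^2n/T^2=n^{-0.9+o(1)}$. By (40), for $z$ near $0$ the map $w\mapsto m_0(z+tw)$ preserves the rectangle $|\operatorname{Re}w|\le\ell^2$, $1\le\operatorname{Im}w\le2$. Its fixed point lies there, so $\operatorname{Im}m_t(i0)=\pi/2+o(1)$. In the original units the density is $(1+o(1))n/(2T)=(1+o(1))\rho$.

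The process $\mathrm{Sine}_1$ is determined by its correlation functions. With (38), we conclude that

$$\{\rho E:\ E\in\operatorname{spec}h\}\ \to\ \mathrm{Sine}_1\quad\text{in distribution}. \tag{41}$$

### C. Level statistics

The eigenvalues $E(\kappa)$ of $h(\theta+\kappa L)$ increase with velocity $\dot E=a\sum_bL_bq_b$, and the levels are their zeros. It remains to show that this velocity is asymptotically constant.

Under $\mathbb P^0_E$ the law of $(q_b)$ is invariant under permutations of the vertices. Expand the second moment of $\sum_b(L_b-\langle L\rangle)q_b$. Equal and adjacent pairs of bonds contribute $o(1)$, by (9) and (37). For disjoint pairs, $\mathbb E^0_E\,q_bq_{b'}$ is a constant of size $O(V^{-4})$. The coefficients of these pairs sum to $O(V^3)$, because the sum over all pairs vanishes. Hence $\sum_bL_bq_b-\langle L\rangle\to0$ in mean square.

Since $\bar d=\rho\bar a\langle L\rangle$, (8) and (9) give, for each fixed $C$,

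$$\mathbb E\sum_{|\rho E|\le C}\Big|\frac{\rho\dot E}{\bar d}-1\Big|=\rho\int_{-C/\rho}^{C/\rho}\mathbb E^0_E\Big|\frac{\sum_bL_bq_b}{\langle L\rangle}-\frac{\bar a}a\Big|\,dE\to0 .$$

By stationarity this holds at every $\kappa$, and it can be integrated over $|\bar d\kappa|\le C$. In any fixed box of the $(\bar d\kappa,\rho E)$ plane, all eigenvalue curves are therefore within $o(1)$ of straight lines of slope one, with probability tending to one.

On bounded sets, the points of $\mathcal X_V$ thus correspond bijectively to the points $-\rho E(0)$, with error $o(1)$. Since $\mathrm{Sine}_1$ is invariant under reflection, (41) proves part (i). ∎

## VII. CONCLUSIONS

Both kinds of spectral statistics observed in [3] for time reversal invariant, fully connected graphs occur as exact limits. They are separated by the threshold $\Lambda_c=(3\sqrt3/\pi^2)\log V$, for every admissible choice of bond lengths. No average is used other than the one over the spectrum. Because $\Lambda=\lambda/(vk)$, the threshold can be read as a mobility edge in the wavenumber, with Poisson statistics below it and GOE statistics above it.

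The classical dynamics gives no sign of the transition. A classical particle leaves its bond after about $V\Lambda^2/4$ reflections, which is far less than the Heisenberg time $2B$ on both sides. The threshold is set by resonances on all scales between $V^{-1}$ and $1$, whose combined effect is measured by the operator (17).

The theorem takes the spectral average before the limit $V\to\infty$ and gives no rate of convergence. It does not cover the critical point $\gamma=\gamma_c$ or the endpoints $\gamma=0$ and $\gamma=\infty$. In particular, the argument for the level velocities uses $\Lambda\to\infty$ and does not apply to Neumann conditions.
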